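# Near-Logarithmic Approximation for Submodular Perfect Matchings and Matroid Intersection Bases in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the maximization of a monotone submodular function over the common bases of two matroids of rank $K$ on a ground set $E$, which includes bipartite perfect matchings. Chekuri, Rohwedder, Singer, Vondrák and Zenklusen gave an $\Omega(1/\log K)$-approximation in quasi-polynomial time and showed that this ratio is almost optimal. The best ratio known in polynomial time, due to Rohwedder, is $2^{-O(\sqrt{\log|E|\log\log|E|})}$.

We give a deterministic $\Omega(1/\log^{1+\epsilon}K)$-approximation in time $|E|^{O(1/\epsilon)}$, which nearly matches the hardness bound. More generally, if the solution may fall short of cardinality $K$ by an $\eta$ fraction, we obtain the ratio $\Omega(1/\log^{1+\epsilon}(2/\eta))$ within the same time, for every $\eta$.

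Both results come from the first polynomial-time polylogarithmic approximation for Submodular Orienteering. That algorithm also yields a polynomial-time $O(\log^{2+\epsilon}k)$-approximation for Group Steiner Tree with $k$ groups in general undirected graphs.

## 1 Introduction

Monotone submodular maximization admits constant-factor approximations under many packing constraints, among them the intersection of two matroids [LSV10]. The picture changes when the solution is also required to be large. Given matroids $\mathcal M_1=(E,\mathcal I_1)$ and $\mathcal M_2=(E,\mathcal I_2)$ and a monotone submodular $f\colon 2^E\to\mathbb R_+$, we look for a most valuable common independent set with exactly $K$ elements. Bipartite perfect matching is the basic example. The problem also arises when a set that is independent in one matroid has to meet fairness quotas [ETNV24, MST26].

Chekuri, Rohwedder, Singer, Vondrák and Zenklusen [CRSVZ26] proved that this problem is equivalent, up to constant factors, to Submodular Orienteering in directed graphs. This nearly determined its approximability in quasi-polynomial time: the ratio $\Omega(1/\log K)$ is achievable, and under complexity assumptions $\omega(\log\log K/\log K)$ is not. In polynomial time, no polylogarithmic ratio was known for either problem.

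We show that polynomial time suffices to come within a factor $O(\log^\epsilon K)$ of their quasi-polynomial guarantee.

### 1.1 Related work

The Recursive Greedy algorithm of Chekuri and Pál [CP05] gives a logarithmic approximation for Submodular Orienteering on $n$ vertices. It enumerates the middle vertex of the walk at each of $\log n$ levels, and so takes quasi-polynomial time. Rohwedder and Zenklusen [RZ26], building on unpublished work of Fischer and Rohwedder, split the walk into many parts and process them by dynamic programming. With constant recursion depth, this loses a factor $O(n^\epsilon)$ in polynomial time. Rohwedder [Roh26] then reduced the loss to $2^{O(\sqrt{\log n\log\log n})}$ by decomposing the graph into rooted subgraphs. The table lists the consequences for common bases.

| Reference | Ratio | Running time |
|---|---|---|
| [CRSVZ26] with [CP05] | $\Omega(1/\log K)$ | $\lvert E\rvert^{O(\log K)}$ |
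| [CRSVZ26] with [RZ26] | $\Omega(1/K^{\epsilon})$ | $\lvert E\rvert^{O(1/\epsilon)}$ |
| [Roh26] | $2^{-O(\sqrt{\log\lvert E\rvert\log\log\lvert E\rvert})}$ | $\lvert E\rvert^{O(1)}$ |
| **Theorem 1** | $\Omega(1/\log^{1+\epsilon}K)$ | $\lvert E\rvert^{O(1/\epsilon)}$ |
| **Corollary 2** | $\Omega(1/\log K)$ | $\lvert E\rvert^{O(\log\log K)}$ |

Two bicriteria results are known when cardinality $(1-\eta)K$ is acceptable. Mahabadi, Sarkar and Tarnawski [MST26] obtain the ratio $\Omega(\eta)$. The local search of [CRSVZ26] obtains $1/2-\eta$ in time $|E|^{O(1/\eta^2)}$, which is polynomial only for constant $\eta$.

### 1.2 Our contributions

Throughout, $\epsilon\in(0,1]$ may depend on the input, and hidden constants do not depend on $\epsilon$. All algorithms are deterministic. Running times count arithmetic operations and oracle calls.

**Submodular Matroid Intersection Basis:** We are given two matroids on $E$ by independence oracles, a monotone submodular function $f$ by a value oracle, and an integer $K\ge2$ such that some common independent set has size $K$. The benchmark is
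$$\mathrm{OPT}=\max\{f(S): S\in\mathcal I_1\cap\mathcal I_2,\ |S|=K\}.$$

**Submodular Orienteering:** We are given a directed graph on a set $V$ of $n\geq 2$ vertices, nonnegative rational arc lengths $l$, vertices $s$ and $t$ (possibly equal), a budget $L\ge\mathrm{dist}(s,t)$, and a monotone submodular function $f$ on $V$. An $s$-$t$ walk $W$ is *feasible* if $l(W)\le L$, and its value is $f(V(W))$. Let $\mathrm{OPT}_q$ be the largest value of a set of at most $q$ vertices that lie on a common feasible walk. The optimum is thus $\mathrm{OPT}_n$.

Our main result meets the cardinality constraint exactly.

**Theorem 1.** *In time $|E|^{O(1/\epsilon)}$ one can find $T\in\mathcal I_1\cap\mathcal I_2$ with $|T|=K$ and $f(T)\ge\Omega(1/\log^{1+\epsilon}K)\cdot\mathrm{OPT}$.*

The choice $\epsilon=1/\log\log K$ recovers the ratio of [CRSVZ26] with an exponentially smaller exponent in the running time.

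**Corollary 2.** *For $K\ge4$, Submodular Matroid Intersection Basis has an $\Omega(1/\log K)$-approximation in time $|E|^{O(\log\log K)}$.*

Theorem 1 is the case $\eta=1/(K+1)$ of the following tradeoff.

**Theorem 3.** *Given any $\eta\in(0,1]$, in time $|E|^{O(1/\epsilon)}$ one can find $T\in\mathcal I_1\cap\mathcal I_2$ with $(1-\eta)K\le|T|\le K$ and $f(T)\ge\Omega\big(1/\log^{1+\epsilon}(2/\eta)\big)\cdot\mathrm{OPT}$.*

For example, giving up $K/\log K$ elements yields the ratio $\Omega(1/(\log\log K)^{1+\epsilon})$ in polynomial time. Section 5 shows that the dependence on $\eta$ is nearly optimal when $\eta$ is polynomially small. For constant $\eta$, we do not improve the factor $1/2-\eta$ of [CRSVZ26].

The main work goes into the following theorem.

**Theorem 4.** *Given an instance of Submodular Orienteering and an integer $q\ge1$, in time $n^{O(1/\epsilon)}$ one can find a feasible walk of value at least $\mathrm{OPT}_q/(128\log^{1+\epsilon}(8q))$.*

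To prove it, we view a walk as a chain in an ordered set and run the multiway Recursive Greedy of [CP05, RZ26]. The new step is to avoid guessing the split points exactly. If we sacrifice a short stretch of the optimal chain around a split point, then any element between the two ends of that stretch can serve as the split point, even one off the optimal chain.

Suppose that the current subproblem has $x$ elements and that $y$ of them can serve. Then one of these appears among the first $O((x/y)\log n)$ entries of a precomputed list. On average, $y$ is at least the size of a subproblem $O(1/\epsilon)$ levels further down. The ratios $x/y$ therefore telescope along a typical branch, and all guesses on that branch together cost $n^{O(1/\epsilon)}$. The algorithm abandons every branch that costs more.

Several ingredients have precedents. Randomly shifted dissections with approximate crossing points appear in Arora's scheme for Euclidean TSP [Aro98]. Telescoping ratios of volumes are familiar from region growing and metric embeddings [Sey95, FRT04, BM04]. Representing a reachability set by its first element in an ordering goes back to Cohen [Coh97] and is also used in [Roh26].

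Theorem 1 follows from Theorem 4 by the reduction of [CRSVZ26]. In Section 4 we prove a version of their reduction in full and extend it to give Theorem 3.

**Applications to fairness and network design:** The next guarantee was previously available only in quasi-polynomial time, where [CRSVZ26] obtain the ratio $\Omega(1/\log|E|)$.

**Corollary 5.** *Let $(E,\mathcal I)$ be a matroid, let $E=E_1\sqcup\dots\sqcup E_m$, and let $\ell_i\le k_i$ be nonnegative integers. Call $S\in\mathcal I$ fair if $\ell_i\le|S\cap E_i|\le k_i$ for all $i$. If a fair set exists, then in time $|E|^{O(1/\epsilon)}$ one can find a fair set whose value is an $\Omega(1/\log^{1+\epsilon}|E|)$ fraction of the best.*

Group Steiner Tree asks for a cheapest tree that meets each of $k\geq 2$ given vertex sets in an undirected graph with nonnegative edge costs. To our knowledge, the best previous polynomial-time factor in general graphs is $O(\log n\log g\log k)$, where $g$ is the largest group size [GKR00, FRT04]. This is cubic in the logarithm in the worst case. For each fixed $\epsilon$, the factor $\log^{2-\epsilon}k$ is impossible unless NP has quasi-polynomial Las Vegas algorithms [HK03].

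**Corollary 6.** *Group Steiner Tree has an $O(\log^{2+\epsilon}k)$-approximation in time $n^{O(1/\epsilon)}k^{O(1)}$.*

## 2 Preliminaries

We write $\log$ for the binary logarithm, and $w(S)=\sum_{e\in S}w(e)$ for a weight function $w$.

**Submodular functions:** We assume $f(\emptyset)=0$ and write $f(A\mid X)=f(A\cup X)-f(X)$. For monotone submodular $f$, the function $f(\cdot\mid X)$ is monotone, submodular and subadditive, and $f(A\mid X)$ does not increase when $X$ grows.

The *marginal weights* of an ordered set $S=\{e_1,\dots,e_m\}$ are $w(e_i)=f(e_i\mid\{e_1,\dots,e_{i-1}\})\geq 0$.

**Fact 7.** *We have $w(S)=f(S)$, and $w(S')\le f(S')$ for every $S'\subseteq S$.*

For the inequality, sum $w(e_i)\le f(e_i\mid S'\cap\{e_1,\dots,e_{i-1}\})$ over $e_i\in S'$.

**Preorders:** A preorder $\preceq$ is a reflexive and transitive relation. A *chain* is a set of pairwise comparable elements. For $s\preceq t$, the *interval* $I(s,t)$ is the nonempty set $\{v:s\preceq v\preceq t\}$.

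**Matroid intersection:** We need two classical results.

**Lemma 8** (Brualdi [Bru69]). *For bases $B,O$ of a matroid, there is a bijection $\sigma\colon B\setminus O\to O\setminus B$ such that $B-b+\sigma(b)$ is a basis for every $b\in B\setminus O$.*

**Lemma 9** (Edmonds; see [Sch03, Chapter 41]). *A point in the base polytopes of two matroids is a convex combination of incidence vectors of common bases. For arbitrary weights, a maximum-weight common basis, if one exists, can be found in polynomial time.*

## 3 Approximation for Submodular Orienteering

Set $\alpha(q)=64\log^{1+\epsilon}(8q)$. We first prove the following statement about chains, and return to walks in Section 3.4.

**Theorem 10.** *Given a preorder on $n\geq 2$ elements, a monotone submodular function $f$ on them, and an integer $q\ge1$, in time $n^{O(1/\epsilon)}$ one can find a chain $P$ such that $f(P)\ge f(C)/\alpha(q)$ for every chain $C$ with $|C|\le q$.*

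We may assume $q\le n$. Add an element $\bot$ strictly below all others and an element $\top$ strictly above all others. The function $f$ ignores both, and we delete them from the output. Let $N=n+2$, and define
$$d=\lceil\log^\epsilon(8q)\rceil,\qquad r=\lceil\log_d(8q)\rceil,\qquad \kappa=\lceil\log_d(3r)\rceil,$$
$$\Lambda=4\lceil1+2\ln N\rceil,\qquad \Gamma_0=\big(\Lambda^rN^{\kappa+2}\big)^8 .$$
The recursion has depth $r$ and splits a chain into $d$ parts at each level. Since $\log(8q)\ge3$, we have
$$2\le d\le2\log^\epsilon(8q),\qquad 1\le r\le2\log(8q),\qquad \kappa\le4+1/\epsilon. \tag{1}$$

### 3.1 Recursive Greedy with an allowance

We begin by ranking the elements of each interval so that its large subintervals are hit early.

**Lemma 11.** *For every pair $s\preceq t$, one can compute in polynomial time a bijection $\rho_{s,t}\colon I(s,t)\to\{1,\dots,|I(s,t)|\}$ such that every interval $J\subseteq I(s,t)$ contains an element $p$ with*
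$$\rho_{s,t}(p)\le\Lambda\cdot\frac{|I(s,t)|}{|J|}.$$

*Proof.* Let $I=I(s,t)$. For $i=0,\dots,\lceil\log N\rceil$, let $\mathcal F_i$ be the family of intervals $J\subseteq I$ with $|J|\ge2^{-i}|I|$. It has at most $N^2$ members. By averaging, for every subfamily some element lies in at least a $2^{-i}$ fraction of its members. After $2^i\Lambda/4$ greedy choices, at most $N^2e^{-\Lambda/4}<1$ members are not hit. This gives a hitting set $H_i$ for $\mathcal F_i$ with $|H_i|\le2^i\Lambda/4$.

List $H_0,H_1,\dots$ and then the rest of $I$, omitting repetitions. Let $\rho_{s,t}$ be the position in this list. Given $J$, take the least $i$ with $J\in\mathcal F_i$. Then $2^i\le2|I|/|J|$, and $J$ contains an element of rank at most $|H_0|+\dots+|H_i|\le2^{i+1}\Lambda/4\le\Lambda|I|/|J|$. ∎

A call of the algorithm receives a depth $j$, endpoints $s\preceq t$, a set $X$ of elements already chosen, and an *allowance* $\Gamma>0$. It pays for each recursive call by dividing the allowance by the ranks of the new endpoints.

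> **Algorithm 1:** $\mathrm{Chain}(j,s,t,\Gamma,X)$
>
> 1. If $\Gamma<1$, return $\emptyset$.
> 2. If $j=r$, return $\{v\}$ for an element $v\in I(s,t)$ maximizing $f(v\mid X)$.
> 3. Set $P_0(v)=\emptyset$ for all $v\in I(s,t)$.
> 4. For $i=1,\dots,d$ and each $v\in I(s,t)$, let $P_i(v)$ maximize $f(\cdot\mid X)$ among the sets
> $$P_{i-1}(u)\ \cup\ \mathrm{Chain}\Big(j+1,\ u,\ v,\ \frac{\Gamma}{\rho_{s,t}(u)\,\rho_{s,t}(v)},\ X\cup P_{i-1}(u)\Big),\qquad u\in I(s,v).$$
> 5. Return a set $P_d(v)$, $v\in I(s,t)$, that maximizes $f(\cdot\mid X)$.

Our output is $\mathrm{Chain}(0,\bot,\top,\Gamma_0,\emptyset)$. Every call returns a chain inside $I(s,t)$. Indeed, by induction each candidate for $P_i(v)$ is the union of a chain in $I(s,u)$ and a chain in $I(u,v)$, and so is a chain in $I(s,v)$.

### 3.2 Analysis of approximation guarantee

The next definition records one complete set of guesses.

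**Definition 12.** A *pivot tree* is a complete ordered $d$-ary tree of depth $r$ in which each node $a$ carries a pair $s_a\preceq t_a$, subject to the following conditions.

1. The root carries $(\bot,\top)$.
2. For each inner node $a$ with children $a_1,\dots,a_d$, there are *pivots* $p_0\preceq\dots\preceq p_d$ in $I(s_a,t_a)$ such that $a_i$ carries $(p_{i-1},p_i)$.
3. Each leaf $a$ has a *target* in $I(s_a,t_a)$.

The *price* $\pi$ of the root is $1$, and
$$\pi(a_i)=\pi(a)\cdot\rho_{s_a,t_a}(p_{i-1})\cdot\rho_{s_a,t_a}(p_i).$$
The *yield* of the tree is the set of targets of leaves with price at most $\Gamma_0$.

The Recursive Greedy argument of [CP05, RZ26] shows that the algorithm competes with the yield of every pivot tree.

**Lemma 13.** *If some pivot tree has yield $Z$, then the output has value at least $f(Z)/(dr)$.*

*Proof.* For a node $a$, let $Z_a$ be the set of targets of leaves in its subtree with price at most $\Gamma_0$. Let $\gamma_j=1+(r-j)(d-1)$. We show, from the leaves upward, that for every node $a$ of depth $j$ and every set $X$, the chain $P=\mathrm{Chain}(j,s_a,t_a,\Gamma_0/\pi(a),X)$ satisfies
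$$\gamma_j\,f(P\mid X)\ge f(Z_a\mid X).$$
At the root this gives the lemma, because $\gamma_0\le dr$.

If $\pi(a)>\Gamma_0$, then $Z_a=\emptyset$, since prices never decrease down the tree. Assume therefore that $\pi(a)\le\Gamma_0$. If $a$ is a leaf, its target is a candidate in step 2, and the claim follows.

Otherwise, let $p_0,\dots,p_d$ be the pivots of $a$ and put $Q_i=P_i(p_i)$. The choice $u=p_{i-1}$, $v=p_i$ in step 4 makes a call with the endpoints of $a_i$ and allowance $\Gamma_0/\pi(a_i)$. By induction,
$$f(Q_i\mid X)\ge f(Q_{i-1}\mid X)+\frac{f(Z_{a_i}\mid X\cup Q_{i-1})}{\gamma_{j+1}}. \tag{2}$$
In particular, $f(Q_i\mid X)\le f(Q_d\mid X)\le f(P\mid X)$ for all $i$. Hence $Y=Q_1\cup\dots\cup Q_{d-1}$ satisfies $f(Y\mid X)\le(d-1)f(P\mid X)$. Summing (2) over $i$ gives
$$\gamma_{j+1}f(P\mid X)\ \ge\ \sum_{i=1}^df(Z_{a_i}\mid X\cup Y)\ \ge\ f(Z_a\mid X\cup Y)\ \ge\ f(Z_a\mid X)-f(Y\mid X).$$
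The claim follows, since $\gamma_j=\gamma_{j+1}+d-1$. ∎

The central lemma says that the allowance $\Gamma_0$ is large enough.

**Lemma 14.** *For every chain $C$ of the input preorder with $|C|\le q$ and $f(C)>0$, there is a pivot tree whose yield $Z$ satisfies $f(Z)\ge f(C)/16$.*

By (1) we have $16dr\le\alpha(q)$. Lemmas 13 and 14 therefore give the ratio in Theorem 10.

#### 3.2.1 Proof of Lemma 14

We spread $C$ along the real line according to value and overlay a randomly shifted pattern of blocks and gaps. The pivots come from the gaps and the targets from the smallest blocks. The randomness is used only in this proof.

**Spreading out the chain.** Write $C=\{c_1,\dots,c_m\}$ with $c_1\preceq\dots\preceq c_m$. Let $w_i$ be the marginal weight of $c_i$ divided by $f(C)$, so that $\sum_iw_i=1$. Define an order-preserving map on $\mathbb R$ by
$$z(y)=\begin{cases}\bot&\text{if }y\le0,\\ c_i&\text{if }w_1+\dots+w_{i-1}<y\le w_1+\dots+w_i,\\ \top&\text{if }y>1.\end{cases}$$
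To a real segment $S=[y,y']$ we associate the interval $J(S)=I(z(y),z(y'))$. It contains *all* elements of the preorder between $z(y)$ and $z(y')$, whether or not they belong to $C$. If $S\subseteq S'$, then $J(S)\subseteq J(S')$.

For $0<\ell\le1$, let
$$\phi(\ell)=\frac12\int_{-\infty}^{\infty}\ln\big|J([y,y+\ell])\big|\,dy .$$
The integrand is a step function with values in $[0,\ln N]$. It vanishes outside $[-\ell,1]$, because $I(\bot,\bot)$ and $I(\top,\top)$ are singletons. Thus $0\le\phi(\ell)\le\ln N$. Moreover, $\phi$ is nondecreasing.

Let $\xi$ be uniform in $[-1,1]$. If $S\subseteq[0,1]$ is a segment of length $\ell$, then the left end of $S+\xi$ is uniform on a segment of length $2$ that contains $[-\ell,1]$. Consequently,
$$\mathbb E\big[\ln|J(S+\xi)|\big]=\phi(\ell), \tag{3}$$
wherever $S$ lies in $[0,1]$.

**Blocks and gaps.** Let $\delta=1/(3r)$ and $\beta=d+(d+1)\delta$. Since $\beta/d\le1+1/(2r)$ and $d^\kappa\ge3r$, we have
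$$\beta^r\le2d^r\qquad\text{and}\qquad\delta\ge\beta^{-\kappa}. \tag{4}$$
Each node $a$ of depth $j$ in the complete $d$-ary tree receives a segment $S_a\subseteq[0,1]$ of length $\beta^{-j}$, its *block*. The root receives $[0,1]$. The block of an inner node $a$ of depth $j$ is cut into consecutive closed segments
$$G_0,\ S_{a_1},\ G_1,\ S_{a_2},\ \dots,\ S_{a_d},\ G_d,$$
where each *gap* $G_i$ has length $\delta\beta^{-(j+1)}$. The lengths add up by the definition of $\beta$. This pattern does not depend on $\xi$.

**The pivot tree for a given shift.** We choose the pivots from the root downward, maintaining
$$J(S_a+\xi)\subseteq I(s_a,t_a). \tag{5}$$
This holds at the root. At an inner node $a$, (5) implies $J(G_i+\xi)\subseteq I(s_a,t_a)$. Let $p_i$ be the element of $J(G_i+\xi)$ of least rank. By Lemma 11,
$$\rho_{s_a,t_a}(p_i)\le\Lambda\cdot\frac{|I(s_a,t_a)|}{|J(G_i+\xi)|}. \tag{6}$$
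If $S_{a_i}+\xi=[y,y']$, then $p_{i-1}\preceq z(y)\preceq z(y')\preceq p_i$. So the pivots are in order, and (5) holds for $a_i$. Both $p_{i-1}$ and $p_i$ lie in the interval $J(S_a+\xi)$, which gives
$$I(s_{a_i},t_{a_i})\subseteq J(S_a+\xi). \tag{7}$$
For a leaf $a$, let $y_a$ be the left end of $S_a$ and take $z(y_a+\xi)$ as its target. By (5), the result is a pivot tree.

**The expected price of a leaf.** Fix a leaf $a$. Let $I_j$ be the interval between the two elements carried by its ancestor of depth $j$. For $j\ge1$, let $G_j^-$ and $G_j^+$ be the two gaps that flank this ancestor's block inside its parent's block. They have length $\delta\beta^{-j}$. By (6),
$$\ln\pi(a)\le\sum_{j=1}^r\Big(2\ln\Lambda+2\ln|I_{j-1}|-\ln|J(G_j^-+\xi)|-\ln|J(G_j^++\xi)|\Big).$$
Put $\phi_j=\phi(\beta^{-j})$ for $j\ge0$, and $\phi_{-1}=\ln N$. Then $\mathbb E[\ln|I_{j-1}|]\le\phi_{j-2}$. For $j=1$ this holds because $|I_0|=N$, and for $j\ge2$ it follows from (7) and (3). Also, by (3) and (4),
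$$\mathbb E\big[\ln|J(G_j^\pm+\xi)|\big]=\phi(\delta\beta^{-j})\ge\phi_{j+\kappa}.$$
The resulting sum telescopes:
$$\sum_{j=1}^r(\phi_{j-2}-\phi_{j+\kappa})=\sum_{i=-1}^{\kappa}(\phi_i-\phi_{i+r})\le(\kappa+2)\ln N .$$
Therefore
$$\mathbb E[\ln\pi(a)]\le2r\ln\Lambda+2(\kappa+2)\ln N=\tfrac14\ln\Gamma_0 .$$
As $\ln\pi(a)\ge0$, Markov's inequality gives $\Pr[\pi(a)>\Gamma_0]\le1/4$.

**The value of the yield.** Call a leaf $a$ *good* if $\pi(a)\le\Gamma_0$ and $y_a+\xi\in(0,1]$. The second event has probability $1/2$, so each leaf is good with probability at least $1/4$. Fix a shift with at least $d^r/4$ good leaves, and let $Z$ be the yield of its tree.

Every good leaf has its target in $Z\cap C$. The points $y_a+\xi$ are at least $\beta^{-r}$ apart, so $c_i$ is the target of at most $w_i\beta^r+1$ leaves. Using (4) and $d^r\ge8q$, we obtain
$$\frac{d^r}{4}\ \le\ \beta^r\sum_{i:\,c_i\in Z}w_i+q\ \le\ 2d^r\sum_{i:\,c_i\in Z}w_i+\frac{d^r}{8}.$$
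Hence $\sum_{i:\,c_i\in Z}w_i\ge1/16$, and Fact 7 gives $f(Z)\ge f(Z\cap C)\ge f(C)/16$. ∎

### 3.3 Analysis of running time

A call is *live* if its allowance is at least $1$. Other calls return at once, and a live call does $N^{O(1)}$ work outside its live subcalls. So it suffices to count live calls.

We claim that a call of depth $j$ and allowance $\Gamma$ generates at most $(4d)^{r-j}\Gamma^2$ live calls, itself included. This is clear if $\Gamma<1$ or $j=r$. Otherwise, each pair of ranks occurs at most $d$ times in step 4. By induction, the count is at most
$$1+d\sum_{x,y\ge1}(4d)^{r-j-1}\frac{\Gamma^2}{x^2y^2}\ \le\ 1+3d\,(4d)^{r-j-1}\Gamma^2\ \le\ (4d)^{r-j}\Gamma^2,$$
where we used $\big(\sum_{x\geq 1}x^{-2}\big)^2<3$.

It remains to bound $(4d)^r\Gamma_0^2$. First, $(4d)^r\le d^{3r}\le(8qd)^3=N^{O(1)}$. Second, $N^{\kappa+2}=N^{O(1/\epsilon)}$ by (1). Third, $x/\log x$ is increasing for $x\ge3$ and $q\le N$, so
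$$r\le1+\frac{\log(8q)}{\epsilon\log\log(8q)}\le1+\frac{\log(8N)}{\epsilon\log\log(8N)}.$$
Since $\log\Lambda=O(\log\log(8N))$, this gives $\Lambda^r=N^{O(1/\epsilon)}$. The total time is $N^{O(1/\epsilon)}$, which completes the proof of Theorem 10. ∎

### 3.4 From chains to walks

Small integer budgets are handled by the usual time expansion.

**Lemma 15.** *If all lengths and $L$ are integers, then in time $(n(L+1))^{O(1/\epsilon)}$ one can find a feasible walk with at most $n^2$ arcs and value at least $\mathrm{OPT}_q/\alpha(q)$.*

*Proof.* Consider the pairs $(v,x)\in V\times\mathbb Z$ with $\mathrm{dist}(s,v)\le x\le L-\mathrm{dist}(v,t)$. Let $(u,x)\preceq(v,y)$ if $x+\mathrm{dist}(u,v)\le y$. By the triangle inequality, this is a preorder. Give a set of pairs the $f$-value of its set of first coordinates. This function is monotone and submodular.

Suppose a feasible walk visits a set $Q$. Pair each vertex of $Q$ with the length traveled up to its first visit. This gives a chain of size $|Q|$ and value $f(Q)$.

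Conversely, given a chain, keep one pair for each vertex that occurs, and sort these as $(v_1,x_1)\preceq\dots\preceq(v_m,x_m)$. Join $s,v_1,\dots,v_m,t$ by shortest simple paths. The walk has at least the value of the chain and at most $(n+1)(n-1)$ arcs. Its length is at most $x_1+\sum_{i<m}(x_{i+1}-x_i)+(L-x_m)=L$, or is $\mathrm{dist}(s,t)\le L$ if the chain is empty. Now apply Theorem 10. ∎

For arbitrary lengths we use an excess argument in the style of Bansal, Blum, Chawla and Meyerson [BBCM04]. A reduction that removes the budget at a constant loss also appears in [Roh26].

*Proof of Theorem 4.* Assume $\mathrm{OPT}_q>0$. Let $Q=\{v_1,\dots,v_m\}$ attain it, listed in the order of first visits by a feasible walk. Take the least $i$ with $f(\{v_1,\dots,v_i\})\ge f(Q)/2$. By subadditivity, also $f(\{v_i,\dots,v_m\})\ge f(Q)/2$. Put $c=v_i$ and
$$\Delta=L-\mathrm{dist}(s,c)-\mathrm{dist}(c,t)\ge0 .$$
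Split the walk at its first visit to $c$. One of the two parts is an $a$-$b$ walk $W^*$ of length at most $\mathrm{dist}(a,b)+\Delta/2$, where $(a,b)$ is $(s,c)$ or $(c,t)$. It visits a subset of $Q$ of value at least $f(Q)/2$. By joining the vertices of this subset with shortest paths, we may assume that $W^*$ has at most $n^2$ arcs.

Restrict the graph to the vertices reachable from $a$, and define
$$\bar l(u,v)=l(u,v)+\mathrm{dist}(a,u)-\mathrm{dist}(a,v)\ge0 .$$
Every $a$-$b$ walk $W$ has $\bar l(W)=l(W)-\mathrm{dist}(a,b)$. In particular, $\bar l(W^*)\le\Delta/2$. We define integer lengths $l'$ and a budget $L'$ as follows.

- If $\Delta>0$, let $l'=\lceil2n^2\bar l/\Delta\rceil$ and $L'=2n^2$.
- If $\Delta=0$, let $l'$ be $0$ on the arcs with $\bar l=0$ and $1$ on the others, and let $L'=0$.

In both cases $l'(W^*)\le L'$, and $l'(W)\le L'$ implies $\bar l(W)\le\Delta$. Lemma 15 thus finds an $a$-$b$ walk of length at most $\mathrm{dist}(a,b)+\Delta$ and value at least $f(Q)/(2\alpha(q))$. Using a shortest path for the other part gives an $s$-$t$ walk of length at most $L$. The algorithm tries every $c$ with $\Delta\ge0$ and both choices of $(a,b)$, and keeps the best walk. ∎

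### 3.5 Group Steiner Tree

We apply the covering argument that [CP05, CRSVZ26] use for their hardness results.

*Proof of Corollary 6.* Let $c^*$ be the optimal cost. By enumeration, we may assume that we know a vertex $v$ of an optimal tree. If $R$ is the largest distance from $v$ to a group, then $R\le c^*\le kR$. So after trying $O(\log k)$ values, we may also assume that we know $L$ with $2c^*\le L\le4c^*$.

Replace each edge by two opposite arcs, let $s=t=v$, and let $f$ count the groups that are hit and not yet covered. A traversal of the optimal tree is feasible, so $\mathrm{OPT}_k$ is the number of uncovered groups. Theorem 4 covers a $1/(2\alpha(k))$ fraction of them at cost at most $L$. After $O(\alpha(k)\log k)$ rounds, all groups are covered. The walks all pass through $v$, so their union is connected, and it costs $O(\log^{2+\epsilon}k)\cdot c^*$. We run this many rounds for each guess and return a spanning tree of the cheapest union that covers all groups. ∎

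## 4 Approximation for Submodular Matroid Intersection Basis

We now prove Theorem 3, and with it Theorem 1. As in [CRSVZ26], we improve a common basis by solving orienteering problems in its exchange digraph, with marginal weights as lengths. To obtain the tradeoff, we add dummy elements. They allow long exchange cycles to be cut into short ones, at a price for each cut.

Let $D=\lfloor\eta K\rfloor$. Set $h=K$ if $D=0$, and $h=\lceil K/D\rceil$ otherwise. In both cases $h\le\lceil2/\eta\rceil$. Throughout this section, let
$$\alpha=\lceil\alpha(h)\rceil=O\big(\log^{1+\epsilon}(2/\eta)\big).$$

Let $U$ be a set of $K+1$ dummy elements, which $f$ ignores. Extend each $\mathcal M_i$ to $E\cup U$ by declaring $S$ independent if $S\cap E\in\mathcal I_i$ and $|S|\le K$. This is a truncation of the direct sum of $\mathcal M_i$ with a free matroid, so it is a matroid of rank $K$. From now on, bases refer to the extended matroids. We seek a valuable common basis with at most $D$ dummies.

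The algorithm works with a goal value $\tau>0$. Let $\theta=\tau/K$, and define the potential
$$\Psi(B)=f(B)-h\theta\,|B\cap U|.$$

### 4.1 From closed walks to better bases

Let $B$ be a common basis. If $D\ge1$, choose a dummy $u\in U\setminus B$ and set $V_B=E\cup B\cup\{u\}$. If $D=0$, we will always have $B\subseteq E$. In that case we set $V_B=E$ and omit all terms involving $u$. Either way, $|V_B|\le n:=2|E|+1$.

The exchange digraph $\mathcal D(B)$ has vertex set $V_B$. For $b\in B$ and $e\in V_B\setminus B$, it has the arc $(b,e)$ if $B-b+e$ is a basis of the first matroid, and the arc $(e,b)$ if $B-b+e$ is a basis of the second. The dummy $u$ is joined to every $b\in B$ in both directions.

Order $B$ arbitrarily, let $w$ be its marginal weights, and define
$$\lambda(b)=\lceil w(b)/\theta\rceil\quad(b\in B),\qquad\lambda(u)=h,\qquad\lambda(e)=0\quad(e\in E\setminus B).$$
The length of an arc is the $\lambda$-value of its head. We write $\lambda(W)$ for the length of a walk $W$, counting arcs with multiplicity. A closed walk $W$ through a vertex of $B$ is *profitable* if
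$$f(V(W)\mid B)\ge\theta\,(\lambda(W)+1).$$

The next proof applies the averaging argument of [CRSVZ26, Section 4.1] to a whole closed walk at once.

**Lemma 16.** *Given a profitable walk $W$ with at most $n^2$ arcs, one can find in polynomial time a common basis $B'\subseteq V_B$ with $\Psi(B')\ge\Psi(B)+\theta/n^2$.*

*Proof.* Let $A=V(W)\setminus B$, which is nonempty because $f(A\mid B)>0$. Append $A$ to the order of $B$, extend $w$ to the marginal weights of $B\cup A$, and set $w=0$ on the rest of $V_B$. Then $w(A)=f(V(W)\mid B)$ and $w(u)=0$. Let $c$ agree with $w$, except that $c(u)=-h\theta$.

For a common basis $B'\subseteq V_B$, Fact 7 and monotonicity give $f(B')\ge w(B')$, while $f(B)=w(B)$. The only possible dummy in $B'\setminus B$ is $u$. Hence
$$\Psi(B')-\Psi(B)\ge c(B')-c(B). \tag{8}$$

The walk has $m$ arcs leaving $B$ and $m$ arcs entering $B$, for some $1\le m\le n^2$. It enters and leaves each vertex $v$ equally often, say $m_v$ times. Consider the point
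$$x=\mathbf 1_B+\frac1m\Big(\sum_{v\in A}m_v\mathbf 1_{\{v\}}-\sum_{b\in B}m_b\mathbf 1_{\{b\}}\Big).$$
It is the average of $\mathbf 1_{B-b+e}$ over the arcs $(b,e)$ of $W$ that leave $B$. It is also the average of $\mathbf 1_{B-b+e}$ over the arcs $(e,b)$ of $W$ that enter $B$. So $x$ lies in both base polytopes. By Lemma 9, it is a convex combination of common bases, all contained in $V_B$.

Let $B'$ maximize $c$ among the common bases in $V_B$. Then $c(B')\ge c^{\top}x$, and so
$$m\,\big(c(B')-c(B)\big)\ \ge\ \sum_{v\in A}m_vw(v)-m_uh\theta-\sum_{b\in B}m_bw(b)\ \ge\ w(A)-\theta\lambda(W)\ \ge\ \theta .$$
Together with (8), this proves the lemma. ∎

### 4.2 The full algorithm

> **Algorithm 2:** Local improvement with goal $\tau$
>
> 1. Let $B\subseteq E$ be any common independent set of size $K$.
> 2. While $f(B)<\tau$:
>    - For each $b\in B$ and each $L\in\{0,\dots,6K\}$, apply Lemma 15 to $\mathcal D(B)$ with $s=t=b$, budget $L$, objective $f(\cdot\mid B)$ and $q=h$.
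>    - If one of the walks found is profitable, replace $B$ by the basis from Lemma 16. Otherwise, leave the loop.
> 3. Return $B\cap E$.

Let $M$ be the largest value $f(\{e\})$ of an element $e\in E$ that lies in some set of $\mathcal I_1\cap\mathcal I_2$ of size $K$. It can be computed by matroid intersection, and $M\le\mathrm{OPT}\le KM$. If $M=0$, any feasible set is optimal. Otherwise, we run Algorithm 2 with $\tau=2^iM/(8\alpha)$ for $i=0,\dots,\lfloor\log K\rfloor$ and output the best result. One of these goals satisfies
$$8\alpha\tau\le\mathrm{OPT}<16\alpha\tau. \tag{9}$$

### 4.3 Analysis of approximation guarantee

We first check that every run returns at least $K-D\ge(1-\eta)K$ elements. If $D=0$, no dummy is ever available. Let $D\ge1$. The potential starts out nonnegative and only increases. So at the start of each iteration,
$$h\theta\,|B\cap U|\le f(B)<K\theta,$$
and hence $|B\cap U|<K/h\le D$. An iteration adds at most one dummy, so the final basis has at most $D$ of them.

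To bound the value, we cut long exchange cycles into pieces, as in the local search analyses of [LSV10, CRSVZ26]. Because of Lemma 16, the pieces need not be feasible exchanges.

**Lemma 17.** *Suppose that $f(B)<\tau$ and $\mathrm{OPT}\ge8\alpha\tau$. Then $\mathcal D(B)$ has a cycle $C$ with at most $h$ vertices in $E\setminus B$ such that $\lambda(C)\le6K$ and $f(V(C)\mid B)\ge\alpha\theta(\lambda(C)+1)$.*

*Proof.* Let $O\subseteq E$ be an optimal solution. It is a common basis. Lemma 8 gives bijections $\sigma_1,\sigma_2\colon B\setminus O\to O\setminus B$ for the two matroids. The arcs $(b,\sigma_1(b))$ and $(\sigma_2(b),b)$ form vertex-disjoint cycles in $\mathcal D(B)$ that cover the symmetric difference of $B$ and $O$.

Keep each cycle that has at most $h$ elements of $O$. If $D=0$, this applies to all of them. For a cycle $b_1,e_1,\dots,b_m,e_m$ with $m>h$, where $e_1,\dots,e_m\in O$, divide $1,\dots,m$ into $\lceil m/h\rceil\le2m/h$ runs of at most $h$ consecutive indices. For each run $i,\dots,j$, form the cycle
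$$u,\ b_i,\ e_i,\ \dots,\ b_j,\ e_j,\ b_{j+1},\ u,$$
where $b_{m+1}=b_1$. Let $\mathcal C$ consist of the kept cycles and the new ones.

The cycles in $\mathcal C$ partition $O\setminus B$ into nonempty sets, so $|\mathcal C|\le K$. Each $b\in B$ lies on at most two of them, and $u$ lies on at most $2K/h$. Since $\sum_{b\in B}\lambda(b)\le f(B)/\theta+K\le2K$, we get
$$\sum_{C\in\mathcal C}\lambda(C)\le6K\qquad\text{and}\qquad\sum_{C\in\mathcal C}(\lambda(C)+1)\le7K.$$
On the other hand, subadditivity and $\alpha\ge1$ give
$$\sum_{C\in\mathcal C}f(V(C)\mid B)\ge f(O\mid B)\ge\mathrm{OPT}-f(B)>7\alpha\tau=7K\alpha\theta .$$
Comparing the last two sums yields the required cycle. ∎

Consider the run in which (9) holds. In any iteration, let $C$ be the cycle from Lemma 17. The call with $b\in V(C)\cap B$ and $L=\lambda(C)$ has $\mathrm{OPT}_h\ge\alpha\theta(L+1)$, as witnessed by the set $V(C)\cap(E\setminus B)$. It therefore returns a walk of length at most $L$ and value at least $\theta(L+1)$, which is profitable. So this run ends only when $f(B)\ge\tau>\mathrm{OPT}/(16\alpha)$. This is the ratio claimed in Theorem 3.

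### 4.4 Analysis of running time

At the start of every iteration we have $0\le\Psi(B)<K\theta$, and every update raises $\Psi$ by at least $\theta/n^2$. Each of the $O(\log K)$ runs thus has $O(Kn^2)$ iterations. An iteration solves at most one weighted matroid intersection problem and makes $O(K^2)$ calls to Lemma 15, each with at most $n$ vertices and budget at most $6K$. The total time is $|E|^{O(1/\epsilon)}$. This completes the proofs of Theorems 3 and 1. ∎

### 4.5 Exact fairness constraints

*Proof of Corollary 5.* We use the known reduction to common bases; see [ETNV24] and [CRSVZ26, Section 4.6]. For $K\ge\sum_i\ell_i$, define
$$\mu(S)=\sum_i\max\{|S\cap E_i|,\ell_i\},\qquad\mathcal I_K=\{S\subseteq E:\ \mu(S)\le K\text{ and }|S\cap E_i|\le k_i\text{ for all }i\}.$$
A set of size $K$ belongs to $\mathcal I_K$ exactly when it meets all quotas.

The family $\mathcal I_K$ is down-closed. To see that it is a matroid, take $S,S'\in\mathcal I_K$ with $|S|<|S'|$, and consider the parts $E_i$ in which $S'$ has more elements than $S$. If $|S\cap E_i|<\ell_i$ for one of them, an element of $(S'\setminus S)\cap E_i$ can be added to $S$ without changing $\mu$. Otherwise, comparing term by term gives $\mu(S')-\mu(S)\ge|S'|-|S|\ge1$. Then $\mu(S)<K$, and an element of $S'\setminus S$ from any of these parts can be added.

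Apply Theorem 1 to $\mathcal I$ and $\mathcal I_K$ for every feasible $K\le|E|$, handling $K\le1$ by enumeration, and return the best set. ∎

## 5 Hardness for nearly perfect matchings

We use the following result of [CRSVZ26, Section 5]. Assume the projection games conjecture and $\mathrm{NP}\not\subseteq\bigcap_{\delta>0}\mathrm{ZPTIME}(2^{n^\delta})$. Then no quasi-polynomial time algorithm achieves the ratio $\omega(\log\log n/\log n)$ for monotone submodular perfect matching in bipartite graphs on $n$ vertices.

Theorem 1 is within a factor $O(\log^\epsilon K\log\log K)$ of this bound. A padding argument shows the same for Theorem 3 when $\eta$ is polynomially small.

**Proposition 18.** *Fix $\gamma\in(0,1]$. Under the assumptions above, no quasi-polynomial time algorithm, given a bipartite graph with perfect matchings of size $K$, always finds a matching of size at least $(1-K^{-\gamma})K$ and value $\omega(\log\log K/\log K)\cdot\mathrm{OPT}$.*

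*Proof.* Take a perfect matching instance with optimum $\mathrm{OPT}_0>0$, and delete the edges that lie in no perfect matching. If $m$ edges remain, then every edge set has value at most $m\cdot\mathrm{OPT}_0$. Form $t=\lceil m^{3/\gamma}\rceil$ disjoint copies and add up their objectives. Then $\mathrm{OPT}=t\cdot\mathrm{OPT}_0$ and $t\le K\le tm$, so $\log K=\Theta(\log m)$.

A matching of size at least $K-K^{1-\gamma}$ is imperfect in at most $K^{1-\gamma}\le t^{1-\gamma}m\le t/m^2$ copies. These copies contribute at most $\mathrm{OPT}/m$. If the matching has value at least $\rho\cdot\mathrm{OPT}$ with $\rho>1/m$, then in some copy it is perfect and has value at least $(\rho-1/m)\,\mathrm{OPT}_0$. For $\rho=\omega(\log\log K/\log K)$, this contradicts the cited hardness result. ∎

## 6 Tool and Computational Resource Disclosure

This paper and its proofs were produced by an AI model (Claude). No proof relies on a computer calculation.
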